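\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\dham}{d_{\mathrm{H}}}
\newcommand{\tmix}{t_{\mathrm{mix}}}

\title{Cutoff by Coarse Ricci Curvature\\ for Lattice Particle Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider translation invariant, finite range spin systems with positive rates on the discrete torus of any dimension. We prove that if the transition kernel contracts the Hamming Wasserstein distance at some time, uniformly in the volume, then the system has cutoff with a bounded window. Reversibility, monotonicity and a Gibbsian stationary law are not assumed. The main step shows that such a contraction is equivalent to a Bakry--\'Emery gradient bound with a prefactor, and to a uniform local Poincar\'e inequality. It is also stable under small changes of the rates. Applications include nonlinear perturbations of noisy linear systems, and non-reversible perturbations of the Ising Glauber dynamics at all temperatures above the critical one.
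\end{abstract}

\noindent\emph{AMS subject classifications:} 60K35, 60J27, 60E15.\\
\emph{Keywords:} Ricci curvature, cutoff, interacting particle system, path coupling, Poincar\'e inequality.

\section{Introduction}
Let $P_x^t$ be the law at time $t$ of a spin system started from the configuration $x$, and let $W_1$ be the Wasserstein distance built on the Hamming distance $\dham$. The coarse Ricci curvature at time $t$ is
\[\kappa_t=1-\max_{x\ne y}\frac{W_1(P_x^t,P_y^t)}{\dham(x,y)},\]
see \cite{Ollivier}, and \cite{Paulin} for its use over several steps. A path coupling argument \cite{BD,DGGJM} in this metric shows that $\kappa_T\ge\kappa>0$, with $T$ and $\kappa$ independent of the volume. On a torus of side $L$, this gives a mixing time of order at most $\log L$.

Rapidly mixing spin systems are expected to have cutoff: their distance from equilibrium should fall from near $1$ to near $0$ in a negligible part of the mixing time. For the Ising model on transitive graphs, this prediction is due to Peres (see \cite{LLP}). Salez \cite{Salez} showed that curvature can account for cutoff in general chains, but his quantitative condition does not cover single-site dynamics. The later criteria of Pedrotti and Salez \cite{PS1,PS2} do cover them. These require Bakry--\'Emery curvature or a local Poincar\'e inequality, which concern the $\ell^2$ norm of the gradient, whereas $\kappa_t$ controls its $\ell^\infty$ norm. To our knowledge it has remained open, even on lattices, whether positive coarse Ricci curvature implies cutoff for spin systems.

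We prove that it does, for every translation invariant, finite range system with positive rates on $(\Z/L\Z)^d$. The window is bounded, from every initial state. The time $T$ is arbitrary, so the curvature may be negative at small times, and nothing is assumed about the coupling that achieves the contraction. Cutoff follows from the inequalities
\[|\nabla P_tf|^2\le Ce^{-ct}P_t|\nabla f|^2,\qquad \Var_{P_x^t}(f)\le C\,P_t|\nabla f|^2(x),\]
each of which turns out to be equivalent to positive curvature at some time.

An $\ell^2$ bound requires the effects of distant spins to be almost orthogonal. The difficulty is that an optimal coupling may erase a discrepancy by rearranging the randomness of the whole torus. We show that this is never necessary: a spin is forgotten even by an observer who sees all the randomness outside a box around it. An entropy count proves this when the surrounding configuration is stationary. We then use the curvature at two different time scales to pass to arbitrary surroundings.

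The paper is arranged as follows. Section \ref{SecPrelim} fixes the notation, and Section \ref{SecResults} states the results. Section \ref{SecAppl} treats two families of examples. The gradient bounds are proven in Section \ref{SecProofs}.

We close this section with some comments on earlier work. Lubetzky and Sly proved cutoff on lattices for the Ising model \cite{LS1}, with a bounded window for all $\beta<\beta_c$ \cite{LS3}. They also treated other reversible systems, at sufficiently high temperature in the non-monotone case \cite{LS2}. Yang and Sly \cite{YS} obtained a bounded window for the Potts model at sufficiently high temperature. The noisy voter model is treated in \cite{CPS,CL}. These works also locate the cutoff, which we do not attempt. The step from a local Poincar\'e inequality to a bounded window is due to \cite{PS2}.

For reversible dynamics, equivalences between mixing conditions and functional inequalities go back to \cite{SZ}. Finite-size conditions for ergodicity appear in \cite{MS}, and \cite{CDR} proves that exponential ergodicity of an attractive system survives small perturbations. Our entropy count combines two known ideas. Entropy increments control total variation distances, as in \cite{BDKY}, and entropy enters a box only through its boundary, as in \cite{MT}. The passage from polynomial to exponential decay is in the spirit of \cite{Holley}.

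\section{Preliminaries}\label{SecPrelim}
Fix integers $d,\rho\ge1$, a spin space $S=\{1,\dots,q\}$ with $q\ge2$, and $0<\epsilon\le1/q$. A constant is called \emph{structural} if it depends only on $d,\rho,q,\epsilon$. The letters $c,C$ denote positive constants that may change from line to line. They never depend on $L$.

Let $\Lambda=(\Z/L\Z)^d$ with $L\ge2\rho+1$. We write $|v-w|$ for the sup-distance on $\Lambda$, $B_r(v)$ for the closed ball, and $B_r=B_r(0)$. For $x\in S^\Lambda$, let $x^{v,a}$ be $x$ with the spin at $v$ replaced by $a$. The configuration $x^{A,\zeta}$ is defined likewise for $\zeta\in S^A$.

\subsection{Particle systems}
\begin{definition}[Rule]
A \emph{rule} $p$ assigns to each $\sigma\in S^{\{-\rho,\dots,\rho\}^d}$ a distribution $p(\cdot|\sigma)$ on $S$, with $p(a|\sigma)\ge\epsilon$ for all $a$. Let $p_v(a|x)$ be its value on the pattern of $x$ around $v$. The associated dynamics has semigroup $P_t=e^{t\LL}$, where
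\[\LL f(x)=\sum_{v,a}p_v(a|x)D_{v,a}f(x),\qquad D_{v,a}f(x):=f(x^{v,a})-f(x).\]
\end{definition}
Up to a change of the time unit, every translation invariant, finite range, single-site dynamics with strictly positive rates has this form. The stationary law $\pi$ is unique, and hence translation invariant. Put
\[|\nabla f|^2:=\sum_{v,a}(D_{v,a}f)^2,\qquad \Gamma(f):=\LL f^2-2f\LL f.\]
Then $\epsilon|\nabla f|^2\le\Gamma(f)\le|\nabla f|^2$, and
\begin{equation}\label{eqvar}
\Var_{P_x^t}(f)=\int_0^tP_{t-s}\Gamma(P_sf)(x)\,\mathrm{d}s.
\end{equation}

We use the following graphical construction. The \emph{marks} $(v,s,U)$ form a Poisson process of unit intensity on $\Lambda\times(0,\infty)\times[0,1)$, and $U$ is called the label. Let $I_a:=[(a-1)\epsilon,a\epsilon)$. At a mark, with current state $x$, cut $[q\epsilon,1)$ into consecutive intervals of lengths $p_v(a|x)-\epsilon$. The spin at $v$ becomes $a$ if $U$ lies in $I_a$ or in the $a$th of these intervals. In particular, a label in $I_a$ produces $a$ whatever the current state is. This defines all the processes $X_t^x\sim P_x^t$ on one probability space.

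A \emph{chain} is a sequence of marks with increasing times, whose consecutive sites are at distance at most $\rho$. Let $\Delta:=(2\rho+1)^d$ and $\lambda:=\rho\lceil e^2\Delta+2\rceil$. The expected number of chains of $j$ marks in $(0,t]$ with a given first site, or a given last site, is at most $(\Delta t)^j/j!$. For an integer $k\ge\lambda(t\vee1)$ and $j=\lfloor k/\rho\rfloor$, this is at most $e^{-j}$. Discrepancies travel along chains, so we obtain the usual finite speed bound, with structural constants.
\begin{itemize}
\item[(FS)] If $k\ge\lambda(t\vee1)$, then outside an event of probability $Ce^{-ck}$, the spin at $w$ at time $t$ is not affected by any change of the initial spins and marks outside $B_k(w)$.
\end{itemize}
Summing over $w$, if $x,y$ differ only at $v$ and $r\ge\lambda(t\vee1)$ is an integer, then
\begin{equation}\label{eqspread}
\E\,\#\{w\notin B_r(v):X_t^x(w)\ne X_t^y(w)\}\le Ce^{-cr}.
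\end{equation}

\subsection{Ricci curvature}
In the definition of $\kappa_t$ it is enough to consider pairs that differ at one site, and
\begin{equation}\label{eqsubmult}
1-\kappa_{t+s}\le(1-\kappa_t)(1-\kappa_s),
\end{equation}
see \cite{Ollivier} and \cite[Sections 2.1 and 3.1]{Paulin}.
\begin{definition}[Positively curved rule]
A rule is \emph{positively curved} if there are $T,\kappa>0$ such that $\kappa_T\ge\kappa$ for infinitely many values of $L$.
\end{definition}

\subsection{Mixing time and cutoff}
For $0<\alpha<1$, let
\[t_x(\alpha):=\inf\{t:\dtv(P_x^t,\pi)\le\alpha\},\qquad\tmix(\alpha):=\max_xt_x(\alpha).\]
The dynamics has \emph{cutoff} if $\tmix(\alpha)/\tmix(1-\alpha)\to1$ as $L\to\infty$, for every $\alpha$.

\section{Results}\label{SecResults}
Section \ref{SecCurv} compares the curvature with the influence of a single spin. Section \ref{SecGrad} gives the gradient and Poincar\'e bounds, and Section \ref{SecCutoff} deduces cutoff.

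\subsection{Bounding the curvature}\label{SecCurv}
Let $\tau(t):=\max_{x,v,a}\dtv(P_x^t,P_{x^{v,a}}^t)$.
\begin{proposition}[Curvature and the influence of one spin]\label{proptau}
For every integer $r\ge\lambda(t\vee1)$, with structural constants,
\[\tau(t)\le1-\kappa_t\le2|B_r|\tau(t)+Ce^{-cr}.\]
\end{proposition}
\begin{proof}
The first bound holds because $\dtv\le W_1$. For the second, let $f$ be $1$-Lipschitz, and let $x,y$ differ only at $v$. Write $\bar z$ for $z$ with all spins in $B_r(v)$ set to $1$. Since $|f(z)-f(\bar z)|\le|B_r|$, the means of $f(z)-f(\bar z)$ under $P_x^t$ and $P_y^t$ differ by at most $2|B_r|\tau(t)$. By \eqref{eqspread}, the means of $f(\bar z)$ differ by at most $Ce^{-cr}$. Kantorovich duality completes the proof.
\end{proof}
In particular, $1-\kappa_t\le C(1+t)^d$. So if $\kappa_T\ge\kappa>0$ on some torus, then \eqref{eqsubmult} gives, on that torus,
\begin{equation}\label{eqH}
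\dtv(P_x^t,P_y^t)\le Me^{-\gamma t}\dham(x,y)\quad\text{for all }x,y,t,
\end{equation}
where $M,\gamma>0$ depend only on $T,\kappa$ and the structural parameters.

\subsection{Gradient and Poincar\'e bounds}\label{SecGrad}
The next theorem is proven in Section \ref{SecProofs}.
\begin{thm}[Gradient bounds from positive curvature]\label{thmmain}
Given $T,\kappa>0$, there are $L_0,\eta,c,C>0$, depending only on $T,\kappa,d,\rho,q,\epsilon$, with the following property. Suppose that a rule $p$ has $\kappa_T\ge\kappa$ on one torus of side at least $L_0$. Let $\tilde p$ be any rule with $\max|\tilde p-p|\le\eta$, for example $p$ itself. Then on every torus, and for all $f$ and $x$, the dynamics of $\tilde p$ satisfies
\begin{align}
|\nabla P_tf|^2(x)&\le Ce^{-ct}\,\Var_{P_x^t}(f)&&\text{for }t\ge1,\label{eqrev}\\
\Var_{P_x^t}(f)&\le C\,P_t|\nabla f|^2(x)&&\text{for }t\ge0,\label{eqloc}\\
|\nabla P_tf|^2(x)&\le Ce^{-ct}\,P_t|\nabla f|^2(x)&&\text{for }t\ge0.\label{eqBE}
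\end{align}
\end{thm}

\begin{proposition}[Decay of variance]\label{propdecay}
If \eqref{eqloc} holds with constant $C$, then with $c=\epsilon/C$,
\begin{equation}\label{eqdecay}
\Var_{P_x^t}(P_sf)\le e^{-cs}\,\Var_{P_x^{t+s}}(f)\quad\text{for all }s,t\ge0.
\end{equation}
Moreover, $\Var_\pi(f)\le C\,\E_\pi|\nabla f|^2$ and $\Var_\pi(P_sf)\le e^{-cs}\Var_\pi(f)$.
\end{proposition}
\begin{proof}
The function $V(u):=\Var_{P_x^{t+u}}(P_{s-u}f)$ satisfies
\[V'(u)=P_{t+u}\Gamma(P_{s-u}f)(x)\ge cV(u).\]
This gives \eqref{eqdecay}. For the other claims, let $t\to\infty$.
\end{proof}

\begin{proposition}[Converse]\label{propconv}
Any one of \eqref{eqrev}, \eqref{eqloc} and \eqref{eqBE} implies that $\kappa_T\ge1/2$, for some $T$ depending only on its constants and the structural parameters.
\end{proposition}
\begin{proof}
By Proposition \ref{proptau}, it suffices to show that $\tau(t)\le Ce^{-ct}$. This is immediate from \eqref{eqrev}. Next, \eqref{eqBE} implies \eqref{eqloc} by \eqref{eqvar}. Finally, assume \eqref{eqloc}. The density of $P^1_{x^{v,a}}$ with respect to $P_x^1$ has a bounded second moment, by Lemma \ref{lemsurgery}(i) below. For $0\le f\le1$ and $t\ge1$, the Cauchy--Schwarz inequality and \eqref{eqdecay} give
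\[|D_{v,a}P_tf(x)|^2\le C\,\Var_{P_x^1}(P_{t-1}f)\le Ce^{-ct}.\qedhere\]
\end{proof}
\begin{remark}\label{remopen}
We are free to decrease $\epsilon$ and to increase $\rho$ before applying Theorem \ref{thmmain}. Hence the positively curved rules form an open subset of the strictly positive rules of any given range.
\end{remark}

\subsection{Cutoff}\label{SecCutoff}
\begin{thm}[Positive curvature implies cutoff]\label{thmcutoff}
For every positively curved rule there is a constant $C$ such that, for all $L$, all $x$ and all $0<\alpha<1/2$,
\begin{equation}\label{eqwindow}
t_x(\alpha)-t_x(1-\alpha)\le C\log(1/\alpha).
\end{equation}
The same bound holds with $\tmix$ in place of $t_x$. Moreover, $\tmix(1/4)\le C\log L$, and $\tmix(1/4)\to\infty$ as $L\to\infty$. Thus the dynamics has cutoff with a bounded window.
\end{thm}
\begin{proof}
Given \eqref{eqloc}, the window bound is the criterion of \cite{PS2}. We include a short derivation. Let $t=t_x(1-\alpha)$ and $\mu=P_x^t$, so that the measure $\mu\wedge\pi$ has mass at least $\alpha$. Let $g=P_sf$ with $0\le f\le1$. The triangle inequality in $L^2(\mu\wedge\pi)$ and Proposition \ref{propdecay} give
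\[\sqrt\alpha\,|\E_\mu g-\E_\pi g|\le\Var_\mu(g)^{1/2}+\Var_\pi(g)^{1/2}\le e^{-cs/2}.\]
The choice $s=(3/c)\log(1/\alpha)$ proves \eqref{eqwindow}, and maximising over $x$ proves it for $\tmix$. By Proposition \ref{propconv}, \eqref{eqH} holds on every torus, so $\tmix(1/4)\le C\log L$.

Suppose now that $\tmix(1/4)\le t_1$ along a sequence $L\to\infty$. Let $x\equiv1$ and $y\equiv2$, let $f$ be the indicator that the spin at $0$ is $1$, and put $m_L(t):=P_tf(x)-P_tf(y)$. Write $\LL$ as a sum of single-site terms. Each term has norm at most $2$, kills the functions that do not depend on its site, and enlarges the support of a function by at most $\Delta$ sites. Hence $\|\LL^kf\|_\infty\le(2\Delta)^kk!$.

By Taylor's formula, the entire functions $m_L$ are therefore uniformly bounded within distance $1/(4\Delta)$ of $[0,\infty)$. A subsequence converges there to a holomorphic function $m$ with $m(0)=1$. Choose $t>t_1$ with $m(t)\ne0$. The proportion of spins equal to $1$ has means under $P_x^t$ and $P_y^t$ that differ by $m_L(t)$. By \eqref{eqloc}, its variances are at most $C/|\Lambda|$. Thus $\dtv(P_x^t,P_y^t)\to1$ along the subsequence. This is a contradiction, because $t>t_1$ forces this distance to be at most $1/2$.
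\end{proof}
\begin{remark}
We do not prove that the bound $\tmix(1/4)=O(\log L)$ alone implies cutoff. The proof of Lemma \ref{lemworst} uses the factor $\dham(x,y)$ in \eqref{eqH} in an essential way.
\end{remark}

\section{Applications}\label{SecAppl}
In each example we check positive curvature for a special family of rules. Remark \ref{remopen} then extends the conclusions to an open set of rules, which need not share the special structure.

\subsection{Perturbations of linear systems with noise}
Identify $S$ with a finite field. A rule is \emph{linear with noise $\nu>0$} if it has the following form. With probability $\nu$, the new spin at $v$ is uniform. Otherwise it equals $b+\sum_{|u|\le\rho}b_ux(v+u)$, where the coefficients are drawn afresh from an arbitrary fixed joint law.
\begin{proposition}[Curvature of linear systems]
A linear rule with noise $\nu$ satisfies $\tau(t)\le e^{1-\nu t}$ on every torus. Consequently, all rules close enough to it have cutoff with a bounded window, and satisfy \eqref{eqrev}--\eqref{eqBE}.
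\end{proposition}
\begin{proof}
Condition on the times, types and coefficients of the updates. The state at time $t$ is then uniform on a coset of the subspace generated by the noise variables. Take the linear forms that vanish on this subspace, and pull them back to time $0$. They form a space $W_t$. Let $\mathrm{supp}\,W_t$ be the set of sites on which some form in $W_t$ depends. The conditional laws from $x$ and $x^{v,a}$ coincide unless $v\in\mathrm{supp}\,W_t$. By translation invariance, $\tau(t)\le\E|\mathrm{supp}\,W_t|/|\Lambda|$.

Reading the updates backwards shows that $W_t$ has the law at time $t$ of a Markov process on subspaces, started from the whole dual space. A linear update replaces $W$ by a linear image of $W$. A noise update at $v$ keeps only the forms that do not depend on $v$. So the dimension never increases, and it drops at rate at least $\nu|\mathrm{supp}\,W|\ge\nu\dim W$. It follows that
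\[\nu\int_t^\infty\tau(s)\,\mathrm{d}s\le\frac{\E\dim W_t}{|\Lambda|}\le e^{-\nu t}.\]
As $\tau$ is non-increasing, $\tau(t+1/\nu)\le e^{-\nu t}$. The rule is positively curved by Proposition \ref{proptau}.
\end{proof}
This argument produces no local coupling, and none is required. As an example, consider the competition model of \cite{NP} on $\{0,1\}$. A site of type $i$ changes type at rate $f_{1-i}(f_i+\alpha_if_{1-i})$, where $f_0,f_1$ are the local frequencies. For $\alpha_0=\alpha_1\in[0,1]$, this is generated by the linear updates $x(v)\leftarrow x(u)$ and $x(v)\leftarrow x(v)+x(u)+x(w)$. Add symmetric mutations at any positive rate. Then the model has cutoff in every dimension, also when $\alpha_0$ and $\alpha_1$ are different but close enough.

\subsection{Perturbations of the Ising Glauber dynamics}
Let $q=2$, with the spins renamed $\pm$. A rule is attractive if $p(+|\sigma)$ is increasing in $\sigma$. In this case the graphical construction is monotone. Let $\psi(t)$ be the probability that the two processes on $\Z^d$ started from the constant configurations differ at the origin at time $t$.
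\begin{proposition}[Curvature of attractive systems]
An attractive rule with $\liminf_{t\to\infty}t^d\psi(t)=0$ is positively curved.
\end{proposition}
\begin{proof}
Let $\psi_L$ be the same quantity on the torus. By monotonicity and \eqref{eqspread},
\[1-\kappa_t\le|B_r|\psi_L(t)+Ce^{-cr}\quad\text{for }t\ge1,\ r=\lceil\lambda t\rceil.\]
By (FS), $\psi_L(t)\to\psi(t)$ as $L\to\infty$. For a suitable $t$, the right hand side is thus at most $1/2$ for all large $L$.
\end{proof}
For the heat-bath dynamics of the Ising model at any $\beta<\beta_c$, the function $\psi$ decays exponentially \cite{ABF,MO}. Hence every sufficiently small translation invariant perturbation of a given range has cutoff with a bounded window. Its stationary law satisfies a Poincar\'e inequality uniformly in $L$. This includes weak non-reciprocal couplings of either sign.

\section{Proofs of the gradient bounds}\label{SecProofs}
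We first introduce a total variation distance conditioned on the marks outside a set. We bound it in a stationary environment, then in an arbitrary one, and then show that it decays exponentially. Theorem \ref{thmmain} follows by an orthogonality argument.

\subsection{Conditioning on the outside marks}
The constants in this subsection are structural. For $A\subset\Lambda$, let $\OO=\OO_{A,t}$ be the set of marks outside $A$ with times in $(0,t]$. Let $Q^x=Q^x_{A,t}$ be the conditional law of $X_t^x$ given $\OO$, obtained by integrating over the marks in $A$. Define
\[\delta_{A,t}(x,y):=\E\,\dtv(Q^x,Q^y),\qquad\theta(R,t):=\max_{x,a}\delta_{B_R,t}(x,x^{0,a}).\]
Equivalently, $\delta_{A,t}(x,y)$ is the total variation distance between the laws of $(X_t^x,\OO)$ and $(X_t^y,\OO)$. It is a pseudometric bounded by $1$. By data processing, it is non-increasing in $A$ and in $t$. Revealing all the marks up to time $s$ gives
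\begin{equation}\label{eqmarkov}
\delta_{A,s+t}(x,y)\le\E\,\delta_{A,t}(X_s^x,X_s^y).
\end{equation}

Let $A=B_R$, $t\ge1$, and let $k\ge\lambda t$ be an integer. Let $E_k$ be the event that $(B_{R+2k}\setminus B_R)\times(0,t]$ contains no chain of $\lfloor k/\rho\rfloor$ marks. It is determined by the marks in this annulus, and
\begin{equation}\label{eqEk}
\PP(E_k^c)\le C(R+k)^de^{-ck}.
\end{equation}
The \emph{truncated process} is obtained by freezing all spins outside $B_{R+2k}$ at the value $1$. Let $\hat Q^x$ be the conditional law, given $\OO$, of its restriction to $B_{R+k}$ at time $t$.

\begin{lemma}[Locality]\label{lemlocal}
On $E_k$, the restriction of $X_t^x$ to $B_{R+k}$ agrees with the truncated process. Its restriction to the complement of $B_{R+k}$ is determined by $\OO$ and the spins of $x$ outside $B_R$. In particular, if $x=y$ outside $B_R$, then
\begin{equation}\label{eqlocal}
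0\le\delta_{B_R,t}(x,y)-\E\big[\mathbf 1_{E_k}\dtv(\hat Q^x,\hat Q^y)\big]\le\PP(E_k^c).
\end{equation}
\end{lemma}
\begin{proof}
A discrepancy with the truncated process in $B_{R+k}$ can be traced back along a chain in $B_{R+2k}$, which starts within distance $\rho$ of the complement of that ball. Stop this chain at its first mark in $B_{R+k}$. The stopped chain lies in the annulus and has more than $k/\rho$ marks, which is impossible on $E_k$.

Now change the marks and initial spins in $B_R$. A resulting discrepancy outside $B_{R+k}$ can be traced back along a chain outside $B_R$, which starts within distance $\rho$ of $B_R$. Stopping it at its first mark outside $B_{R+k}$ gives the same contradiction.

Thus on $E_k$, the laws $Q^x$ and $Q^y$ are the products of $\hat Q^x$ and $\hat Q^y$ with the same point mass. This gives \eqref{eqlocal}.
\end{proof}

\begin{lemma}[Changing finitely many spins]\label{lemsurgery}\hfill
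\begin{enumerate}
\item[(i)] Let $R\ge\rho$, $t\ge1$, $y=x^{v,a}$ and $\OO=\OO_{B_R(v),t}$. The law of $(X_t^y,\OO)$ has a density $h$ with respect to the law of $(X_t^x,\OO)$, and $\E\,h(X_t^x,\OO)^3\le C$.
\item[(ii)] If $Y\sim\pi$, $\zeta\in S^A$ and $g\ge0$, then $\E\,g(Y^{A,\zeta})\le C^{|A|}(\E\,g(Y)^2)^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A^+$ be the set of sites within distance $\rho$ of $A$. We modify the marks in two steps. First, add a mark at each site of $A$, at an independent uniform time in $(0,1)$. Second, assign a target spin $b$ to each mark in $A^+\times(0,1)$, and give the mark a fresh label, uniform on $I_b$. The targets may depend on the original marks and on the new times.

Let $n_w$ be the number of marks at $w$ in $(0,1)$. If we ignore the labels in $A^+\times(0,1)$, the modified marks have density $\prod_{w\in A}n_w$ with respect to the Poisson law. Given everything else, those labels have a joint density of at most $\prod_{w\in A^+}\epsilon^{-n_w}$. So the full density is at most
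\[\prod_{w\in A^+}(1+n_w)\epsilon^{-n_w},\]
and its third moment under the Poisson law is at most $C^{|A|}$.

For (i), take $A=\{v\}$. As the target of a mark, take the spin of $X^y$ at its site just after its time. Marks outside $A^+$ do not read the spin at $v$. Hence the process started from $x$ with the modified marks agrees with $X^y$ off $v$ at all times, and everywhere after the added mark. The set $\OO$ is unchanged. So $h$ is a conditional expectation of the density above, and Jensen's inequality gives (i).

For (ii), condition on $X_0\sim\pi$. Use the target $\zeta(w)$ at the sites $w\in A$, and the spin of the original process at the sites of $A^+\setminus A$. The modified process equals $X_1^{A,\zeta}$ at time $1$. Since $X_1\sim\pi$, the Cauchy--Schwarz inequality gives (ii).
\end{proof}

\subsection{Forgetting a spin inside a box}
Throughout this subsection we assume \eqref{eqH}, and the constants may also depend on $M$ and $\gamma$. We fix a sufficiently large constant $K$, and let
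\[t:=\lceil K\log R\rceil,\qquad L\ge10R,\]
where $R$ is an integer that is large in terms of all these constants.

\begin{lemma}[Stationary environment]\label{lemavg}
If $Y\sim\pi$, then $\E\,\delta_{B_R(v),t}(Y,Y^{v,a})^2\le R^{-1/2}$ for all $v,a$.
\end{lemma}
\begin{proof}
Let $R'=\lfloor R/2\rfloor$, $A=B_{R'}$ and $\OO=\OO_{A,t}$. Let $X$ be the stationary process. Denote by $\mu_s$ the conditional law of $X_t$ given $\OO$, $X_0$ and all the marks up to time $s$. It is the law $Q^{X_s}_{A,t-s}$ built from the outside marks after time $s$. Put
\[H_s:=\E\,H(\mu_s)=H(X_t\mid X_s,\OO),\]
where $H$ is the Shannon entropy. We estimate $H_0-H_1$ from both sides.

\emph{Lower bound.} The process $\mu_s$ is a martingale. For $s<s'$, the difference $H_s-H_{s'}$ is therefore the expected relative entropy of $\mu_{s'}$ with respect to $\mu_s$. By Pinsker's inequality, it is at least $2\E\,\dtv(\mu_{s'},\mu_s)^2$. Sum this over a partition of $[0,1]$ and let the mesh tend to zero. By Fatou's lemma, keeping only the jumps at the marks in $A$,
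\[H_0-H_1\ge2\int_0^1\sum_{v\in A}\sum_a\E\Big[p_v(a|X_s)\,\dtv\big(Q_{A,t-s}^{X_s^{v,a}},Q_{A,t-s}^{X_s}\big)^2\Big]\mathrm{d}s.\]
Here $X_s\sim\pi$ is independent of the marks after time $s$. Also $A\subset B_R(v)$ for $v\in A$. Jensen's inequality, the monotonicity of $\delta$ and translation invariance now give
\begin{equation}\label{eqlower}
H_0-H_1\ge2\epsilon|A|\sum_a\E\,\delta_{B_R,t}(Y,Y^{0,a})^2.
\end{equation}

\emph{Upper bound.} Let $k=\lambda t$ and $A'=B_{R'-k}$, and let $\pi'$ be the marginal of $\pi$ on $A'$. Let $N$ be the least $j\ge k$ for which the event $E_j$, defined for the ball $A$, occurs. It is a function of $\OO$. By Lemma \ref{lemlocal}, $X_t$ is determined by $(X_0,\OO)$ outside $B_{R'+N}$. Using \eqref{eqEk}, with $K$ large, we get
\begin{equation}\label{eqH0}
H_0\le H(\pi')+\E|B_{R'+N}\setminus A'|\,\log q\le H(\pi')+CR^{d-1}\log R.
\end{equation}

For any $x,y$, let $z$ equal $x$ on $A$ and $y$ elsewhere. Compare $x$ with $z$ by (FS), and $z$ with $y$ by \eqref{eqH}. After averaging over $y\sim\pi$, we see that the marginal of $P_x^{t-1}$ on $A'$ is within $CR^d(e^{-ck}+e^{-\gamma t})$ of $\pi'$. By (FS) again, deleting the outside marks after time $1$ changes $X_t$ on $A'$ with probability at most $CR^de^{-ck}$. After this deletion, the process is independent of $\OO$ given $X_1$.

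Hence, for $K$ large, the expected total variation distance between $\pi'$ and the marginal of $\mu_1$ on $A'$ is at most $1/R$. By Fano's inequality, the entropies of two laws on $S^{A'}$ at distance $\beta$ differ by at most $\beta|A'|\log q+\log2$. Therefore
\[H_1\ge H(\pi')-CR^{d-1}.\]
Together with \eqref{eqlower} and \eqref{eqH0}, this bounds the expectation in the lemma by $C(\log R)/R$.
\end{proof}

We would like to apply Lemma \ref{lemavg} after a burn-in of length $t$. By then, however, one discrepancy may have spread over order $(\log R)^d$ sites, and the factor $C^{|A|}$ in Lemma \ref{lemsurgery} is too large. We therefore split the discrepancy into single sites and use a second, much shorter burn-in.

\begin{lemma}[Arbitrary environment]\label{lemworst}
We have $\theta(2R,3t)\le t^{-d-1}$.
\end{lemma}
\begin{proof}
Let $A=B_{2R}$, $r=\lambda t$, $u=\lceil K'\log t\rceil$ and $\ell=\lambda u$, where the constant $K'$ is chosen below. For $w\in B_r$, define
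\[\Phi_w(y):=\max\{\delta_{A,t}(y,z):z=y\text{ outside }B_\ell(w)\}\in[0,1].\]
For $v\in B_\ell(w)$ we have $B_R(v)\subset A$. Writing $y^\zeta$ for $y^{B_\ell(w),\zeta}$, the triangle inequality gives
\[\Phi_w(y)\le\sum_{\zeta}\sum_{v\in B_\ell(w)}\sum_a\delta_{B_R(v),t}\big(y^\zeta,(y^\zeta)^{v,a}\big).\]
Since $|B_\ell|=O((\log\log R)^d)$, Lemmas \ref{lemsurgery}(ii) and \ref{lemavg} show that
\begin{equation}\label{eqPhi}
\E_\pi\Phi_w\le C^{|B_\ell|}R^{-1/4}\le R^{-1/5}.
\end{equation}

Fix $x$ and $a$. Let $\xi$ equal $x$ on $B_{3R}$, and equal an independent sample from $\pi$ elsewhere. Let $\xi'=\xi^{0,a}$. By \eqref{eqEk} and \eqref{eqlocal}, with $k=\lfloor R/2\rfloor$,
\begin{equation}\label{eqfar}
\delta_{A,3t}(x,x^{0,a})\le\E\,\delta_{A,3t}(\xi,\xi')+1/R.
\end{equation}

\emph{First burn-in.} Let $Y=X_t^\xi$ and $Y'=X_t^{\xi'}$. By \eqref{eqH}, the law of $Y$ is within $M|B_{3R}|e^{-\gamma t}\le1/R$ of $\pi$. Enumerate $B_r$ as $w_1,\dots,w_m$, so that $m\le Ct^d$. Let $Y_j$ equal $Y'$ at $w_1,\dots,w_j$, and $Y$ elsewhere. Then $Y_0=Y$, and $\PP(Y_m\ne Y')\le1/R$ by \eqref{eqspread}.

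\emph{Second burn-in.} Run all the $Y_j$ for a further time $u$ with the same marks, and call the results $Z_j$. Since $\dham(Y_j,Y_0)\le m$, \eqref{eqH} shows that the law of each $Z_j$ is within $Mme^{-\gamma u}+1/R$ of $\pi$. By \eqref{eqspread}, $Z_{j-1}$ and $Z_j$ agree outside $B_\ell(w_j)$, except with probability $Ce^{-c\ell}$. When they do, $\delta_{A,t}(Z_{j-1},Z_j)\le\Phi_{w_j}(Z_j)$.

We have $2t+u\le3t$ for large $R$. So \eqref{eqmarkov}, the triangle inequality and \eqref{eqPhi} give
\begin{align*}
\E\,\delta_{A,3t}(\xi,\xi')&\le\frac1R+\sum_{j=1}^m\E\,\delta_{A,t}(Z_{j-1},Z_j)\\
&\le\frac1R+m\Big(Ce^{-c\ell}+Mme^{-\gamma u}+\frac1R+R^{-1/5}\Big).
\end{align*}
If $K'$ is large enough, this is $o(t^{-d-1})$ as $R\to\infty$. The lemma follows from \eqref{eqfar}.
\end{proof}

\subsection{A finite-size criterion}
The next two lemmas hold for every rule on every torus. They do not assume \eqref{eqH}.

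\begin{lemma}[Exponential decay]\label{lemboot}
There is a structural constant $c_0>0$ with the following property. Suppose that
\begin{equation}\label{eqcrit}
\theta(R_0,t_0)\le c_0t_0^{-d}\quad\text{for some integers }R_0,t_0\ge1.
\end{equation}
Then $\theta(\lceil Ct^2\rceil,t)\le Ce^{-ct}$ for all $t\ge1$, where $c,C$ depend only on $R_0,t_0$ and the structural parameters.
\end{lemma}
\begin{proof}
Let $r=\lambda't_0$, where the structural integer $\lambda'\ge\lambda$ is so large that the right hand side of \eqref{eqspread} is at most $1/8$. Choose $c_0$ so that \eqref{eqcrit} implies $2|B_r|\theta(R_0,t_0)\le1/8$. We claim that for all $R,s\ge0$ and $k\ge\max(R_0,r)$,
\begin{equation}\label{eqrec}
\theta(R+k,t_0+s)\le\tfrac14\theta(R,s)+Ce^{-ck}.
\end{equation}

Let $A=B_{R+k}$, and let $F$ be a $[0,1]$-valued function of $(X_{t_0+s},\OO_{A,t_0+s})$. Let $G(z,o)$ be its conditional mean given $X_{t_0}=z$ and $\OO_{A,t_0}=o$. Changing one spin of $z$ in $B_k$ changes $G$ by at most $\theta(R,s)$. Write $\bar z$ for $z$ with all spins in $B_r$ set to $1$. We compare the means of $G$ for the initial states $x$ and $x^{0,a}$.

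The function $G(z,o)-G(\bar z,o)$ is bounded in absolute value by $|B_r|\theta(R,s)$. Since $A\supset B_{R_0}$, its two means differ by at most
\[2|B_r|\theta(R,s)\theta(R_0,t_0)\le\theta(R,s)/8.\]
For $G(\bar z,o)$, use the same marks for both initial states. Apply \eqref{eqspread} once with radius $r$ and once with radius $k$. The two means differ by at most $\theta(R,s)/8+Ce^{-ck}$. This proves \eqref{eqrec}.

Start from $\theta(0,0)\le1$, and apply \eqref{eqrec} repeatedly, with $k=C'j$ at step $j$. If the integer $C'$ is large, the error at step $j$ is at most $2^{-j-1}$. By induction, $\theta(C'j^2,jt_0)\le2^{-j}$. Monotonicity gives the claim for all $t$.
\end{proof}

\begin{lemma}[Almost orthogonality]\label{lemorth}
Condition \eqref{eqcrit} implies \eqref{eqrev}, with constants depending only on $R_0,t_0$ and the structural parameters.
\end{lemma}
\begin{proof}
Fix $x$, $a$ and $t\ge1$. Let $R=\lceil Ct^2\rceil$ be as in Lemma \ref{lemboot}, with $C\ge\rho$, and let $\OO_v=\OO_{B_R(v),t}$. Let $h_v$ be the density in Lemma \ref{lemsurgery}(i), and put $\Xi_v:=h_v(X_t^x,\OO_v)-1$. Then
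\[D_{v,a}P_tf(x)=\E[f(X_t^x)\Xi_v],\qquad\E[\Xi_v\mid\OO_v]=0.\]
Moreover, $\E|\Xi_v|\le2\theta(R,t)$ and $\E|\Xi_v|^3\le C$. By the Cauchy--Schwarz inequality, $\E\,\Xi_v^2\le Ce^{-ct}$.

Let $k_0=\lceil\lambda t\rceil$. Let $N_v$ be the least $k\ge k_0$ for which the event $E_k$, translated to $v$, occurs. Put $\Xi_{v,k}:=\Xi_v\mathbf 1\{N_v=k\}$. This variable is centred, because $N_v$ is a function of $\OO_v$. On $\{N_v=k\}$, Lemma \ref{lemlocal} shows that $h_v$ is the ratio $\hat Q^{x^{v,a}}/\hat Q^x$, evaluated at the truncated process. Hence $\Xi_{v,k}$ depends only on the marks in $B_{R+2k}(v)$. In particular, $\Xi_{v,k}$ and $\Xi_{w,k}$ are independent when $|v-w|>2R+4k$.

We also have $\E\,\Xi_{v,k}^2\le Ce^{-ck}$. For $k=k_0$, this follows from the bound on $\E\,\Xi_v^2$. For $k>k_0$, H\"older's inequality gives $\E\,\Xi_{v,k}^2\le C\,\PP(E_{k-1}^c)^{1/3}$, and we use \eqref{eqEk} with $R\le Ck^2$.

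Therefore, whenever $\sum_vb_v^2=1$,
\[\Big\|\sum_vb_v\Xi_v\Big\|_2\le\sum_{k\ge k_0}\Big(|B_{2R+4k}|\max_v\E\,\Xi_{v,k}^2\Big)^{1/2}\le Ce^{-ct}.\]
The sum $\sum_vb_vD_{v,a}P_tf(x)$ is the covariance of $f(X_t^x)$ and $\sum_vb_v\Xi_v$. So it is at most $Ce^{-ct}\Var_{P_x^t}(f)^{1/2}$. To finish, optimise over $(b_v)$, square, and sum over $a$.
\end{proof}

\subsection{Proof of the main bounds}
For short times we use the computation of Bakry and \'Emery \cite{BE}.
\begin{lemma}[Short times]\label{lemshort}
Every rule satisfies $|\nabla P_tf|^2\le e^{Ct}P_t|\nabla f|^2$, with $C$ structural.
\end{lemma}
\begin{proof}
For $i=(v,a)$ and $j=(w,b)$, put $p_j=p_w(b|\cdot)$ and
\[J_{ij}:=p_jD_j[(D_ig)^2]-2D_ig\cdot D_i[p_jD_jg].\]
If $v\ne w$, then $D_i$ and $D_j$ commute. With $z=D_iD_jg$, we find
\[J_{ij}=p_jz^2-2(D_ip_j)(D_ig)(D_jg+z).\]
This is non-negative if $|v-w|>\rho$. Otherwise it is at least $-(1+1/\epsilon)(D_ig)^2-(D_jg)^2$. If $v=w$, then only differences between the values $g(x^{v,b})$, $b\in S$, occur, so $|J_{ij}|\le C\sum_b(D_{v,b}g)^2$. Summing,
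\[\LL|\nabla g|^2-2\sum_iD_ig\cdot D_i\LL g=\sum_{i,j}J_{ij}\ge-C|\nabla g|^2.\]
Thus $e^{Cs}P_s|\nabla P_{t-s}f|^2$ is non-decreasing in $s\in[0,t]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
The hypothesis gives \eqref{eqH} for $p$ on one torus, with $M,\gamma$ independent of its size. Take $R$ large, $t=\lceil K\log R\rceil$ and $L_0=10R$. By Lemma \ref{lemworst}, $\theta(2R,3t)\le t^{-d-1}$ for $p$ on that torus.

Apply \eqref{eqlocal} with radius $2R$, time $3t$ and $k=\lfloor R/2\rfloor$. The truncated process lives in $B_{3R}$, so the expectation in \eqref{eqlocal} is the same on all tori of side at least $L_0$. The update maps of $p$ and $\tilde p$ agree on all inputs, unless the label falls in a set of measure $C\eta$. So passing from $p$ to $\tilde p$ changes this expectation by at most $C\eta tR^d$. It follows that for $\tilde p$, on every torus of side at least $L_0$,
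\[\theta(2R,3t)\le t^{-d-1}+1/R+C\eta tR^d.\]
Choosing first $R$ large and then $\eta$ small, we obtain \eqref{eqcrit}.

Now suppose that $L<L_0$. In each unit time interval, with probability bounded below in terms of $L_0$, every site has a mark and its last label lies in $I_1$. This erases the initial state. Hence \eqref{eqcrit} holds with $R_0=L_0$ and a bounded $t_0$. Lemma \ref{lemorth} now gives \eqref{eqrev} on every torus.

Finally, let $t\ge0$ be arbitrary, and put $V=\Var_{P_x^t}(f)$. By the law of total variance, the mean of $y\mapsto\Var_{P_y^s}(f)$ under $P_x^{t-s}$ is at most $V$. Fix $s_0\ge1$. In \eqref{eqvar}, use Lemma \ref{lemshort} for $s\le s_0$ and \eqref{eqrev} for $s>s_0$. This gives
\[V\le s_0e^{Cs_0}P_t|\nabla f|^2(x)+Ce^{-cs_0}V.\]
For $s_0$ large, the last term is at most $V/2$, which proves \eqref{eqloc}. Inequality \eqref{eqBE} follows from \eqref{eqrev} and \eqref{eqloc} when $t\ge1$, and from Lemma \ref{lemshort} when $t<1$.
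\end{proof}

\end{document}
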